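\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{{\cal V}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\eps}{\varepsilon}
\def\qed{\rule{2.3mm}{2.3mm}}

\begin{document}

\title{\bf Failure of the closing lemma and of the Kupka--Smale theorem
for commuting diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Pugh's closing lemma does not extend to actions of $\Z^d$ or
$\R^d$, $d\geq 2$, in any regularity. We construct minimal, real analytic,
volume preserving actions on closed manifolds such that every $C^0$-close
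continuous action is free. For $\Z^2$ such actions exist in dimension five,
and the closing lemma already fails in dimension four. We also give a
cohomological criterion for the persistence of fixed points tangent to the
identity. It implies that the Kupka--Smale theorem fails for smooth actions
of these groups on every closed manifold of dimension at least two. As an
application, we disprove the general density theorem for $\Z^2$ and $\R^2$
on every closed manifold of dimension at least fifteen.
\end{abstract}

\section{Introduction and main results}

Throughout, $M$ is a closed manifold and $\A$ is one of the groups $\Z^d$ or
$\R^d$, with $d\geq 2$. The $C^0$-topology on continuous actions of $\A$ on
$M$ is defined by the distance
$$\sup\{\dist(\rho(t)x,\rho'(t)x)\ :\ x\in M,\ t\in\A,\ |t|_\infty\leq 1\}.$$
For $r\geq 1$, an action of class $C^r$ is a $d$-tuple of commuting $C^r$
diffeomorphisms or $C^r$ vector fields, and such tuples carry the
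$C^r$-topology. Actions that are $C^r$-close are also $C^0$-close. An action
is {\sl free} if no $t\neq 0$ has a fixed point, and {\sl minimal} if all its
orbits are dense.

The theory of generic diffeomorphisms starts from the following two results,
both of which have counterparts for flows.

\begin{thm}\label{classical} {\rm (\cite{P67, PR83, K63, Sm63})}
{\bf a)} A nonwandering point of a $C^1$ diffeomorphism of $M$ can be made
periodic by an arbitrarily $C^1$-small perturbation. For a $C^1$-generic
diffeomorphism, periodic points are dense in the nonwandering set.

\noindent{\bf b)} For $1\leq r\leq\infty$, all periodic points of a
$C^r$-generic diffeomorphism are hyperbolic.
\end{thm}

Part a) consists of the closing lemma and the general density theorem, and
part b) belongs to the Kupka--Smale theorem. The problem of extending them to
$\A$ is that a perturbation has to preserve the commutation relations, so it
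usually cannot be localized. Roussarie and Weil \cite{RW70} proved a $C^1$
closing lemma for locally free actions of $\R^2$ on 3-manifolds, and Maquera
and Tahzibi \cite{MT06} adapted it to actions with singular orbits. We know of
no earlier proof or counterexample for $C^1$ actions on manifolds of higher
dimension. The counterexamples of Gutierrez \cite{G87} and Herman \cite{H91}
concern a single flow, a restricted class of perturbations, and topologies
finer than $C^1$. See \cite{AZ12} for a survey.

Our first result shows that even the weakest form of the closing lemma is
false for $\A$: it may be impossible to create a single periodic point for a
single element of the group.

\begin{thm}\label{free}
For every $d\geq 2$ and for $\A=\Z^d$ or $\R^d$, there is a minimal, real
analytic, volume preserving action of $\A$ on a closed connected manifold $M$
such that every sufficiently $C^0$-close continuous action is free. One can
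take $\dim M=5$ for $\A=\Z^2$, and $\dim M=7$ for $\A=\R^2$.
\end{thm}

For $\Z^2$, each generator acquires periodic points after a $C^1$-small
perturbation, by Theorem \ref{classical}. Such a perturbation then commutes
with no homeomorphism close to the other generator. If we only ask to close
a given orbit, the dimension can be lowered.

\begin{thm}\label{four}
Let $M$ be the product of a closed orientable surface of genus two and a
2-torus. There are a smooth volume preserving action of $\Z^2$ on $M$ and a
union $M_0\subset M$ of two 2-tori with the following property. For every
compact set $K\subset M\setminus M_0$, no sufficiently $C^0$-close continuous
action has a finite orbit meeting $K$.
\end{thm}

Since volume is preserved, almost every point is recurrent here for every
element of $\Z^2$.

The closest phenomenon known to us occurs on the Cantor set, where aperiodic
tile sets \cite{B66} give open sets of $\Z^2$-actions without finite orbits
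(see \cite{Ho12}). In tiling theory, an irrational plane can be enforced by
rational linear relations among its Pl\"ucker coordinates \cite{L88, BF15}.
Our examples also rest on such relations. They are imposed by the fundamental
group of the manifold.

\medskip

We now turn to part b) of Theorem \ref{classical}. Notions of hyperbolicity
for actions were introduced by Camacho \cite{C73} and by Pugh and Shub
\cite{PS75}. The least one could ask of a Kupka--Smale theorem is that a
generic action have no fixed point with trivial linear part. Stowe's theorem
\cite{St80} says that a fixed point $p$ persists if $H^1(\A,T_pM)=0$, but this
group is never zero when the linear part is trivial. We therefore look at
terms of higher order.

Take coordinates centred at a point $p$ of the $n$-dimensional manifold $M$.
For an action of $\Z^d$ with generators $F_j$, put $u_j=F_j-{\rm id}$. For an
action of $\R^d$, let $u_1,\dots,u_d$ be the generating vector fields. We call
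$p$ a {\sl fixed point of order $m$} if the $(m-1)$-jets of all the $u_j$
vanish at $p$, while some $m$-jet does not. Let $\V^{(s)}$ be the space of
homogeneous polynomial vector fields of degree $s$ on $\R^n$, with
$\V^{(s)}=0$ for $s<0$. If $m\geq2$, the terms of degree $m$ of the $u_j$ form
a commuting tuple $Y=(Y_1,\dots,Y_d)$ in $\V^{(m)}$. It defines complexes
$$\V^{(s-m+1)}\stackrel{\partial}{\longrightarrow}(\V^{(s)})^d
\stackrel{\partial}{\longrightarrow}(\V^{(s+m-1)})^{d(d-1)/2},$$
where $\partial c=([c,Y_j])_j$ and
$\partial w=([Y_i,w_j]-[Y_j,w_i])_{i<j}$. We write $H^{1,s}(Y)$ for the
cohomology in the middle.

\begin{thm}\label{criterion}
Let $p$ be a fixed point of order $m\geq2$ of a smooth action of $\A$. Suppose
that $H^{1,s}(Y)=0$ for $s=0,\dots,m-1$. Then, for every neighborhood $U$ of
$p$, every sufficiently $C^{2m}$-close action has a fixed point of order $m$
in $U$.
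\end{thm}

The proof follows the scheme that Dufour and Wade \cite{DW06} used for Poisson
structures and Lie algebroids, which has its origin in work on integrable
1-forms \cite{CL82}. For $\R^d$ the statement is a variant of theirs and fits
into the framework of Singh \cite{Si22}. What we add is the case of
diffeomorphisms and the existence of tuples satisfying the hypothesis, which
gives the following.

\begin{thm}\label{KS}
Let $\dim M\geq2$ and $m\geq 8$. There is a smooth action of $\A$ on $M$ such
that every sufficiently $C^{2m}$-close action has a fixed point of order $m$.
It can be chosen trivial outside a given ball and arbitrarily
$C^\infty$-close to the trivial action.
\end{thm}

Thus, for $16\leq r\leq\infty$, there is a non-empty $C^r$-open set of actions
each having a fixed point at which the derivative of every element is the
identity.

Section \ref{proofs} contains the proofs of Theorems \ref{free}, \ref{four}
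and \ref{criterion}. Section \ref{examples} supplies the algebraic examples
needed for Theorem \ref{free}, and proves Theorem \ref{KS}. In Section
\ref{density} we transplant the examples of Theorem \ref{free} to arbitrary
manifolds of large dimension.

\section{Proofs of the main theorems}\label{proofs}

Let $V$ and $W$ be finite-dimensional real vector spaces with lattices $L$ and
$L'$. Let $\beta:V\times V\to W$ be an alternating bilinear map with
$\beta(L,L)\subset L'$, and let $P\subset V$ be a subspace of dimension
$d\geq2$. We assume:

\smallskip
\noindent (H1) If $v\in L\setminus\{0\}$, $w\in V$ and $\beta(v,w)=0$, then
$w\in\R v$.

\noindent (H2) $\beta(P,P)=0$.

\noindent (H3) The values of $\beta$ span $W$, and $P$ lies in no proper
subspace of $V$ that is rational with respect to $L$.

\smallskip
\noindent Such data are constructed in Section \ref{examples} for every $d$.
For $d=2$ there is an example with $\dim V+\dim W=7$.

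Let $G=V\times W$, with the group law
$$(v,z)(w,z')=(v+w,\ z+z'+\beta(v,w)).$$
Then $\Lambda=L\times L'$ is a cocompact lattice. Put $N=\Lambda\backslash G$.
By (H2), $P=P\times\{0\}$ is an abelian subgroup of $G$. It acts on $G$ and on
$N$ by right translations, written $g\mapsto g\cdot t$. Choose Euclidean norms
on $V$ and $W$, and give $G$ the left-invariant Riemannian metric which is
their orthogonal sum at the identity. This metric descends to $N$. The
projection $G\to V$ is 1-Lipschitz, and $\dist(g,g\cdot t)\leq|t|$.

\begin{prop}\label{key}
Given $R,\theta>0$, there is $\eps>0$ with the following property. Let
$t_1,\dots,t_d\in P$ satisfy
\begin{equation}\label{basis}
|t_j|\leq R,\qquad \Big|\sum s_jt_j\Big|\geq\theta\sum|s_j|
\quad\mbox{for all } s\in\R^d.
\end{equation}
Let $F_1,\dots,F_d$ be commuting bijections of a set $X$, and let
$\pi:X\to N$ be any map such that
$$\dist\big(\pi(F_jx),\ \pi(x)\cdot t_j\big)<\eps
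\quad\mbox{for all $x$ and $j$.}$$
Then the action of $\Z^d$ generated by the $F_j$ is free.
\end{prop}

\noindent{\it Proof:} Since $N$ is compact, there is $\delta>0$ such that
distinct points in a fibre of $G\to N$ are at distance more than $\delta$.
Let $C$ be a common Lipschitz constant for the right translations by the
$t\in P$ with $|t|\leq R$. Choose $\eps<\theta$ with $2(1+C)\eps<\delta$.

We first lift the action. Let
$\widetilde X=\{(x,g)\in X\times G:\pi(x)=\Lambda g\}$. The group $\Lambda$
acts on $\widetilde X$ through the second coordinate, simply transitively on
each fibre of $\widetilde X\to X$. Define
$\widetilde F_j(x,g)=(F_jx,g')$, where $g'$ is the unique lift of $\pi(F_jx)$
within distance $\eps$ of $g\cdot t_j$. This map commutes with $\Lambda$ and
covers a bijection, so it is a bijection. The second coordinates of
$\widetilde F_i\widetilde F_j(x,g)$ and $\widetilde F_j\widetilde F_i(x,g)$
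lie over the same point of $N$, and both are within $(1+C)\eps$ of
$g\cdot(t_i+t_j)$. Hence they are equal, and we obtain an action
$\widetilde\rho$ of $\Z^d$ on $\widetilde X$ commuting with $\Lambda$.

Let $q:\widetilde X\to G$ be the second coordinate and
$\bar q:\widetilde X\to V$ its projection. Adding up the errors one step at a
time gives, for $\gamma\in\Z^d$ and $\xi\in\widetilde X$,
\begin{equation}\label{displacement}
\dist\big(q(\widetilde\rho(\gamma)\xi),q(\xi)\big)\leq(R+\eps)|\gamma|_1,
\end{equation}
\begin{equation}\label{drift}
\Big|\bar q(\widetilde\rho(\gamma)\xi)-\bar q(\xi)-\sum\gamma_jt_j\Big|
\leq\eps|\gamma|_1.
\end{equation}

Suppose that some $\gamma\neq0$ fixes a point of $X$, and let $\xi$ lie over
that point. Then $\widetilde\rho(\gamma)\xi=\lambda\xi$ for some
$\lambda=(v,z)\in\Lambda$. By (\ref{basis}) and (\ref{drift}), $v\neq0$.

Fix $j$. For $l\geq0$ put $\xi_l=\widetilde F_j^{\,l}\xi$, $g_l=q(\xi_l)$ and
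$w_l=\bar q(\xi_l)$. Because the lifted maps commute with each other and with
$\Lambda$, we have $\widetilde\rho(\gamma)\xi_l=\lambda\xi_l$ with the same
$\lambda$ for every $l$. By (\ref{displacement}) and left invariance, the
sequence
$$g_l^{-1}\lambda g_l=(v,\ z+2\beta(v,w_l))$$
stays in a compact subset of $G$. So $\beta(v,w_l)$ is bounded. By (H1) the
linear map $\beta(v,\cdot)$ has kernel $\R v$, and therefore $w_l$ stays at
bounded distance from this line. On the other hand,
$|w_l-w_0-lt_j|\leq l\eps$ by (\ref{drift}). Dividing by $l$ and letting
$l\to\infty$, we get
$$\dist(t_j,\R v)\leq\eps\qquad(j=1,\dots,d).$$
Choose real numbers $a_1,a_2$ with $|t_j-a_jv|\leq\eps$, and
$(s_1,s_2)\neq0$ with $s_1a_1+s_2a_2=0$. Then
$|s_1t_1+s_2t_2|\leq\eps(|s_1|+|s_2|)$, which contradicts (\ref{basis}).
\hfill\qed

\begin{cor}\label{both}
Fix a basis of $P$, and use it to regard $\A$ as a subgroup of $P$. There is
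$\eps>0$ such that an action $\rho$ of $\A$ on a set $X$ is free whenever
there is a map $\pi:X\to N$ with
$$\dist\big(\pi(\rho(t)x),\ \pi(x)\cdot t\big)<\eps
\quad\mbox{for all $x\in X$ and $t\in\A$ with $|t|_\infty\leq1$.}$$
\end{cor}

\noindent{\it Proof:} For $\Z^d$ this is Proposition \ref{key}. For $\R^d$,
choose $c>0$ such that the closed ball of radius $2c$ in $P$ lies in the cube
$|t|_\infty\leq1$. Take the $\eps$ associated with $R=2c$ and
$\theta=c/\sqrt d$. Suppose that $t\neq0$ has a fixed point. Replacing $t$ by
a multiple, we can write $t=lt_1$, where $l$ is a positive integer and
$c\leq|t_1|\leq2c$. Complete $t_1$ to an orthogonal basis of $P$ by vectors
$t_2,\dots,t_d$ of length $c$. Proposition \ref{key} applies to the maps
$F_j=\rho(t_j)$, so $F_1^l$ has no fixed point. This is a contradiction.
\hfill\qed

\medskip
\noindent{\bf Proof of Theorem \ref{free}:}

\noindent For $\A=\R^d$, take the action of $P$ on $M=N$. It is analytic and
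preserves the Haar volume. Corollary \ref{both}, with $\pi={\rm id}$, shows
that all nearby actions are free. By (H3), the commutator subgroup of $G$ is
$W$, and some $t\in P$ lies in no rational hyperplane of $V$. The linear flow
of $t$ on $V/L$ is then minimal. A flow by translations on a compact
nilmanifold $\Lambda\backslash G$ is minimal as soon as its projection to the
torus $G/\Lambda[G,G]$ is minimal \cite{AGH63}. Hence the action of $P$ is
minimal.

For $\A=\Z^d$, consider the coordinate functions of a $\Z$-basis of $L$, and
choose $d$ of them that are independent on $P$. They give a linear map
$V\to\R^d$ sending $L$ onto $\Z^d$, and so a fibration $N\to\R^d/\Z^d$ with
connected fibres. Let $M$ be the fibre over $0$, and let $t_1,\dots,t_d\in P$
be the vectors that map to the standard basis of $\R^d$. Right translations by
the $t_j$ define an analytic action of $\Z^d$ on $M$ whose suspension is the
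action of $P$ on $N$. It is therefore minimal and volume preserving. We
conclude by applying Corollary \ref{both} to the inclusion $\pi:M\to N$. Here
$\dim M=\dim N-d$.
\hfill\qed

\begin{rmk}
{\bf a)} Corollary \ref{both} also applies to the product of these actions
with the trivial action on any closed manifold. So there are non-empty
$C^0$-open sets of free actions of $\Z^2$ in every dimension $\geq5$, and of
$\R^2$ in every dimension $\geq7$. Restricting the action on $N$ to
$\Z^d\subset P$ gives examples whose generators are isotopic to the identity.

\smallskip
\noindent{\bf b)} Let $D\subset N$ be a finite set that is sufficiently dense.
The maps $x:\Z^d\to D$ satisfying $\dist(x_{n+e_j},x_n\cdot t_j)<\eps$ for all
$n$ and $j$ form a non-empty subshift of finite type. By Proposition
\ref{key}, the shift acts freely on it. One recovers in this way the existence
of aperiodic tile sets.
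\end{rmk}

\noindent{\bf Proof of Theorem \ref{four}:}

\noindent{\it The action.} Write $\omega=\sqrt2$, and denote the Galois
conjugation of $\Z[\omega]$ by a bar. Let
$$L_0=\{(a,\bar a):a\in\Z[\omega]\}\subset\R^2,\qquad T=\R^2/L_0.$$
The matrix $J={\rm diag}(\omega,-\omega)$ preserves $L_0$. For
$n\in\Z^2\setminus\{0\}$, the matrix $J_n=n_1{\rm Id}+n_2J$ is invertible.

Let $\Sigma\to T$ be a holomorphic double cover ramified on a set
$S\subset\Sigma$ of two points. The surface $\Sigma$ has genus two. Lift the
covering map to a map $(y_1,y_2):\widetilde\Sigma\to\R^2$ on the universal
cover. A deck transformation $\sigma\in\pi_1\Sigma$ changes $(y_1,y_2)$ by a
vector $[\sigma]\in L_0$, and $\sigma\mapsto[\sigma]$ is a homomorphism. Fix a
smooth positive area form $\mu$ on $\Sigma$. Let $\varphi_\tau$ be the flow,
on $\Sigma$ and on $\widetilde\Sigma$, of the vector field $X$ defined by
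$i_X\mu=dy_2$. It preserves $\mu$ and $y_2$, and it fixes $S$. Moreover
$X(y_1)\,\mu=dy_1\wedge dy_2$, so $X(y_1)>0$ away from the preimage
$\widetilde S$ of $S$.

On $\widetilde\Sigma\times\R^2$ define
\begin{eqnarray*}
\widetilde F_1(x,a,b)&=&\Big(\varphi_1x,\ a+\int_0^1y_1(\varphi_\tau x)\,d\tau,
\ b+y_2(x)\Big),\\
\widetilde F_2(x,a,b)&=&\Big(\varphi_\omega x,\ a+\int_0^\omega
y_1(\varphi_\tau x)\,d\tau,\ b-\omega y_2(x)\Big).
\end{eqnarray*}
These maps commute. The action $\widetilde\rho$ that they generate is related
to the deck group $\pi_1\Sigma\times L_0$ by
\begin{equation}\label{twist}
\widetilde\rho(n)\circ(\sigma,l)=(\sigma,\ l+J_n[\sigma])\circ\widetilde\rho(n).
\end{equation}
It therefore descends to a volume preserving action on $M=\Sigma\times T$. We
put $M_0=S\times T$ and use a product metric on $M$.

Consider a continuous action that is $\eps$-close to this one. For small
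$\eps$, its generators have unique lifts $\eps$-close to $\widetilde F_1$ and
$\widetilde F_2$. The $\widetilde F_j$ are Lipschitz, so these lifts commute,
as in the proof of Proposition \ref{key}. By uniqueness they satisfy
(\ref{twist}). From now on $\widetilde\rho$ denotes the perturbed lifted
action. Suppose that $\xi$ lies over a point of $K$ whose stabilizer $H$ has
finite index in $\Z^2$. For $n\in H$, write
$\widetilde\rho(n)\xi=(\sigma_n,l_n)\xi$.

\medskip
\noindent{\it The classes $[\sigma_n]$ vanish.} Computing
$\widetilde\rho(n+n')\xi$ in both orders with (\ref{twist}), we find
$$\sigma_{n+n'}=\sigma_{n'}\sigma_n=\sigma_n\sigma_{n'},\qquad
J_n[\sigma_{n'}]=J_{n'}[\sigma_n].$$
Abelian subgroups of $\pi_1\Sigma$ are cyclic, so $\sigma_{n'}=1$ for some
non-zero $n'\in H$. Since $J_{n'}$ is invertible, $[\sigma_n]=0$ for all
$n\in H$.

Choose $p>0$ with $(p,0)\in H$, and let $x_i$ be the
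$\widetilde\Sigma$-component of $\widetilde\rho(i,0)\xi$, for $i\in\Z$. Then
\begin{equation}\label{periodic}
\dist(x_{i+1},\varphi_1x_i)<\eps,\qquad x_{i+p}=\sigma x_i,
\qquad y_1\circ\sigma=y_1,
\end{equation}
where $\sigma=\sigma_{(p,0)}$.

\medskip
\noindent{\it Such a sequence does not exist for small $\eps$.} The function
$e=y_1\circ\varphi_1-y_1$ descends to $\Sigma$. It is non-negative and
vanishes only on $S$. Let $C$ be a Lipschitz constant for $y_1$. Let $D_r$ be
the open $r$-neighborhood of $\widetilde S$, which is a disjoint union of
discs when $r$ is small. Choose $r$ so small that
\begin{itemize}
\item no point over $K$ has its $\widetilde\Sigma$-component in $D_r$;
\item if $x,x'\in D_r$ and $\dist(x',\varphi_1x)<r$, then $x$ and $x'$ lie in
the same disc.
\end{itemize}
Let $\kappa>0$ be the minimum of $e$ outside $D_r$. Choose $r'<r$ with
$Cr'<\kappa/10$. Finally, require that $\eps<r$, and that $C\eps$ be smaller
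than both $\kappa/10$ and the minimum of $e$ outside $D_{r'}$. These choices
depend only on $K$.

A step from $x_i$ to $x_{i+1}$ lowers $y_1$ by at most $\kappa/10$. It raises
$y_1$ if $x_i\notin D_{r'}$, and raises it by at least $9\kappa/10$ if
$x_i\notin D_r$. If the sequence never enters $D_{r'}$, this contradicts
(\ref{periodic}).

Otherwise, let $i<i'$ be consecutive indices at which the sequence is in
$D_{r'}$, and let $c_i,c_{i'}\in\widetilde S$ be the centres of the
corresponding discs. If $x_i,\dots,x_{i'}$ all lie in $D_r$, then
$c_i=c_{i'}$. If they do not, then
$$y_1(c_{i'})-y_1(c_i)\geq\frac{9\kappa}{10}-\frac{\kappa}{10}-2Cr'>0.$$
The second case does occur, because $x_0\notin D_r$. So the values $y_1(c_i)$
form a non-decreasing, non-constant sequence. But this sequence is periodic by
(\ref{periodic}), a contradiction.
\hfill\qed

\medskip
\noindent{\bf Proof of Theorem \ref{criterion}:}

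\noindent We work in a chart with $p=0$, and write $u^0$ for the tuple $(u_j)$
of the given action. Put
$${\cal J}=\bigoplus_{s<m}(\V^{(s)})^d,\qquad
I=\partial\V^{(0)}\subset(\V^{(m-1)})^d,$$
and choose a complement $I'$ of $I$ in ${\cal J}$. For a nearby action $u$ and
a point $q$ near $0$, write
$$u(q+x)=v(x)+h(x),$$
where $v=v(u,q)\in{\cal J}$ is the Taylor polynomial of degree $m-1$ and $h$
vanishes to order $m$ at $0$.

The map $q\mapsto v(u^0,q)$ vanishes at $0$, and its derivative there is
$c\mapsto\partial c$. Its $I$-component is therefore a submersion at $0$. By
the implicit function theorem, for $u$ close to $u^0$ there is a point $q$
with $v(u,q)\in I'$, and $q\to0$ as $u\to u^0$. Fix this $q$. As $u\to u^0$ in
the $C^{2m}$-topology, we have $v\to0$, and $h\to u^0$ in $C^{2m}$ on a fixed
ball. We will prove that $v=0$.

The commutation relations read ${\cal C}_{ij}(u)=0$, where
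${\cal C}_{ij}(u)=[u_i,u_j]$ for $\R^d$, and
$${\cal C}_{ij}(u)=u_j\circ({\rm id}+u_i)-u_j-u_i\circ({\rm id}+u_j)+u_i$$
for $\Z^d$. For small $w\in{\cal J}$, let $\Phi_h(w)$ be the Taylor polynomial
of degree $2m-2$ at $0$ of $({\cal C}_{ij}(w+h))_{i<j}$. Then $\Phi_h(v)=0$.
Also $\Phi_h(0)=0$, because ${\cal C}_{ij}(h)=O(|x|^{2m-1})$.

The map $\Phi_h$ is of class $C^2$, with second derivatives bounded uniformly
for $h$ near $u^0$. For $\R^d$ this holds because $\Phi_h$ is a quadratic
polynomial. For $\Z^d$ it holds because
$(w,x)\mapsto{\cal C}_{ij}(w+h)(x)$ is bounded in $C^{2m}$. In both cases
$D\Phi_h(0)$ depends continuously on $h$.

We claim that $\ker D\Phi_{u^0}(0)\subset I$. The $(i,j)$-component of
$D\Phi_h(0)w$ is the Taylor polynomial of degree $2m-2$ of
$[h_i,w_j]-[h_j,w_i]$ in the case of $\R^d$. In the case of $\Z^d$ it is that
of
$$w_j\circ({\rm id}+h_i)-w_j+\big(Dh_j\circ({\rm id}+h_i)\big)w_i
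\ -\ (i\leftrightarrow j).$$
Take $h=u^0$, and let $w^{(s)}$ be the lowest non-zero homogeneous part of
$w$. Since $m\geq2$, either expression equals
$(\partial w^{(s)})_{ij}+O(|x|^{s+m})$. Now $\partial w^{(s)}$ has degree
$s+m-1\leq2m-2$. So if $w$ is in the kernel, then $\partial w^{(s)}=0$, and
the hypothesis gives $w^{(s)}\in\partial\V^{(s-m+1)}$. This forces $s=m-1$,
and then $w=w^{(s)}\in I$. The claim follows.

Hence $D\Phi_{u^0}(0)$ is injective on $I'$. There are consequently constants
$c,C>0$ such that
$$|\Phi_h(w)|\geq c|w|-C|w|^2$$
for all small $w\in I'$ and all $h$ near $u^0$. Taking $w=v$ gives $v=0$. The
terms of degree $m$ of $u$ at $q$ are close to $Y$, so they are not all zero.
Thus $q$ is a fixed point of order $m$.
\hfill\qed

\section{Examples}\label{examples}

\subsection{A real quadratic field}

Let $d\geq2$ and ${\cal O}=\Z[\sqrt2]$, with Galois conjugation
$a\mapsto\bar a$. Put
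$$V=\R^d\times\R^d,\qquad L=\{(a,\bar a):a\in{\cal O}^d\},\qquad
P=\R^d\times\{0\},$$
$$W={\rm Mat}_d(\R),\qquad
L'=\{c\in{\rm Mat}_d({\cal O}):\bar c=-c^{T}\}.$$
The diagonal entries of $c\in L'$ range over $\sqrt2\,\Z$, and each pair
$(c_{ij},c_{ji})$ with $i<j$ ranges over a lattice in $\R^2$. So $L'$ is a
lattice in $W$. Define
$$\beta\big((x,x'),(y,y')\big)=x\,y'^{\,T}-y\,x'^{\,T}.$$
Then $\beta(L,L)\subset L'$ and $\beta(P,P)=0$.

Let $a\in{\cal O}^d$ be non-zero, so that $\bar a\neq0$ as well. If
$a\,y'^{\,T}=y\,\bar a^{T}$, then $y=\lambda a$ for some real $\lambda$, and it
follows that $y'=\lambda\bar a$. This proves (H1). The values of $\beta$
include all matrices of rank one. The rational linear forms on $V$ are the
forms $b^Tx+\bar b^Tx'$ with $b\in\Q(\sqrt2)^d$, and such a form vanishes on
$P$ only if $b=0$. This proves (H3). Here $\dim N=d^2+2d$.

\subsection{An indefinite quaternion algebra}

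For $d=2$ there is a smaller example. Let $V$ be the real algebra with basis
$1,i,j,ij$ and relations $i^2=-1$, $j^2=3$, $ji=-ij$. It is isomorphic to
${\rm Mat}_2(\R)$. Let $L$ be the $\Z$-span of this basis, let $W$ be the span
of $i,j,ij$, and put $L'=L\cap W$. Denote quaternion conjugation by
$v\mapsto v^*$, and define
$$\beta(v,w)=vw^*-wv^*.$$

The norm form is $vv^*=a^2+b^2-3c^2-3e^2$, where $a,b,c,e$ are the coordinates
of $v$. Descent modulo 3 shows that it does not vanish on $L\setminus\{0\}$.
If $v\in L\setminus\{0\}$ and $\beta(v,w)=0$, then $wv^*$ is a real number.
Multiplying it on the right by $v$ gives $w\in\R v$. This proves (H1).

The element $\zeta=\sqrt3+j$ is non-zero and has norm zero. So $P=V\zeta$ has
dimension two, and $vw^*=0$ for all $v,w\in P$. This proves (H2).

The values $\beta(v,1)$ span $W$. Suppose that $P$ lay in a rational
hyperplane $V_0$. The rational linear map $\bigwedge^2V_0\to W$ induced by
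$\beta$ would then have a non-zero kernel, and so a non-zero rational element
in its kernel. In dimension three every 2-vector is decomposable. We would
obtain independent $v,w\in L$ with $\beta(v,w)=0$, contrary to (H1). This
proves (H3). Here $\dim N=7$.

\subsection{Radial vector fields}

Let $E=\sum x_i\partial_{x_i}$ be the Euler vector field on $\R^n$, $n\geq2$.
If $f$ and $g$ are homogeneous polynomials of the same degree $k$, then $fE$
and $gE$ commute. For $n=2$ these pairs appear in Lins Neto's study of
homogeneous commuting vector fields \cite{LN09}.

\begin{lemma}\label{generic}
Let $k\geq7$. A generic pair $(f,g)$ of real forms of degree $k$ has the
following properties.

\noindent{\rm (i)} $f$ and $g$ are coprime.

\noindent{\rm (ii)} If $A,B\in\V^{(1)}$ and $B(f)=A(g)$, then $A=B=0$.

\noindent{\rm (iii)} If $n=2$, the Jacobian $\Delta=f_xg_y-f_yg_x$ is not in
the ideal $(f,g)$.
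\end{lemma}

\noindent{\it Proof:} Conditions (i) and (ii) are Zariski open. Condition
(iii) follows from the Zariski open condition that $\Delta$ and the products
of $f$ and $g$ with the monomials of degree $k-2$ be linearly independent.
This condition and (i) hold for $(x_1^k,x_2^k)$. It remains to find one pair
satisfying (ii), which we do by a standard interpolation argument.

Take linear forms $\ell_1,\dots,\ell_{2n}$, any $n$ of which are independent,
and put $f=\sum_{j\leq n}\ell_j^k$ and $g=\sum_{j>n}\ell_j^k$. It suffices to
show that a relation $\sum a_j\ell_j^{k-1}=0$ with linear forms $a_j$ is
trivial. Fix $i$, and divide the forms $\ell_j$, $j\neq i$, into three groups
of at most $n-1$ elements. For $\nu=1,2,3$, choose a vector $c_\nu$ on which
the $\nu$-th group vanishes but $\ell_i$ does not. The operator
$D=(\partial_{c_1}\partial_{c_2}\partial_{c_3})^2$ kills
$a_j\ell_j^{k-1}$ for $j\neq i$. Hence
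$$0=D(a_i\ell_i^{k-1})=\kappa\,a_i\ell_i^{k-7}+\kappa'\ell_i^{k-6},$$
with constants $\kappa\neq0$ and $\kappa'$. So $a_i$ is a multiple of
$\ell_i$. Since $D(\ell_i^k)\neq0$, we get $a_i=0$.
\hfill\qed

\begin{lemma}\label{vanishing}
For $(f,g)$ as in Lemma \ref{generic}, the tuple $Y=(fE,gE,0,\dots,0)$
satisfies $H^{1,s}(Y)=0$ for $s=0,\dots,k$.
\end{lemma}

\noindent{\it Proof:} Suppose first that $d=2$. A pair $(A,B)$ in $\V^{(s)}$
is a cocycle if and only if
\begin{equation}\label{cocycle}
(s-1)(fB-gA)=\big(B(f)-A(g)\big)E.
\end{equation}
For $s=1$, property (ii) gives $A=B=0$. Let $s\neq1$. Taking the exterior
product of (\ref{cocycle}) with $E$ and using (i), we obtain
$$A\wedge E=fC,\qquad B\wedge E=gC,\qquad C\wedge E=0,$$
where $C$ is a homogeneous polynomial bivector field of degree $s+1-k$. We use
the exactness of the Koszul complex: a homogeneous polynomial multivector
field of positive degree whose exterior product with $E$ vanishes is itself an
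exterior multiple of $E$. We first reduce to the case $C=0$.

If $s<k-1$, then $C=0$ for degree reasons.

If $s=k$, then $C=c\wedge E$ for a constant vector $c$. The coboundary
$\partial c=\big(fc+c(f)E,\ gc+c(g)E\big)$ has the same $C$, so we subtract
it.

If $s=k-1$, then $C$ is constant, and $C\wedge E=0$ forces $C=0$ unless $n=2$.
Suppose that $n=2$ and $C\neq0$. After scaling,
$C=\partial_x\wedge\partial_y$. The field
$H_f=(f_y\partial_x-f_x\partial_y)/k$ satisfies $H_f\wedge E=fC$, and likewise
for $g$. So $A=H_f+aE$ and $B=H_g+bE$ with polynomials $a$ and $b$. Euler's
identity gives
$$fH_g-gH_f=\frac{\Delta}{k^2}E,\qquad H_g(f)=-H_f(g)=\frac{\Delta}{k}.$$
Equation (\ref{cocycle}) becomes $-(k+2)\Delta=2k^2(fb-ga)$, contrary to
(iii).

We may now assume that $A\wedge E=B\wedge E=0$. If $s=0$, this gives $A=B=0$.
Otherwise $A=aE$ and $B=bE$, with $a$ and $b$ of degree $s-1<k$, and
(\ref{cocycle}) reads $(k-s+1)(fb-ga)=0$. By (i), $a=b=0$. This settles the
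case $d=2$.

For $d>2$, let $(A_1,\dots,A_d)$ be a cocycle and let $j>2$. Then $A_j$
commutes with $fE$ and $gE$, so $(0,A_j)$ is a cocycle for the pair
$(fE,gE)$. It therefore equals $\partial c$ for a constant $c$, with $c=0$ if
$s<k$. The first component gives $fc\wedge E=0$, so $c=0$ and $A_j=0$. The
case $d=2$, applied to $(A_1,A_2)$, finishes the proof.
\hfill\qed

\medskip
\noindent{\bf Proof of Theorem \ref{KS}:}

\noindent Take $k=m-1$, and $f,g$ as in Lemma \ref{generic}. In a chart inside
the given ball, let $\chi$ be a compactly supported smooth function equal to a
constant $\eta>0$ near the origin. Put
$$X_1=\chi fE,\qquad X_2=\chi gE,\qquad X_j=0\quad(j>2).$$
Since $E(f)=kf$ and $E(g)=kg$,
$$[X_1,X_2]=\big(\chi f\,E(\chi g)-\chi g\,E(\chi f)\big)E=0.$$
These fields define an action of $\R^d$ on $M$, and their time-one maps define
an action of $\Z^d$. For both actions the origin is a fixed point of order
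$m$, with leading terms $\eta\,(fE,gE,0,\dots,0)$. Lemma \ref{vanishing} and
Theorem \ref{criterion} show that it persists. Multiplying $\chi$ by a small
constant brings the action as close to the trivial one as we wish.
\hfill\qed

\section{Application: the general density theorem}\label{density}

The proof of Theorem \ref{free} uses the fundamental group of $N$. By making
$N$ an attractor, we can remove all topological restrictions on the ambient
manifold, which may for instance be a sphere.

\begin{prop}\label{attractor}
Let $M$ be a closed manifold of dimension $n\geq2d^2+4d+1$, or of dimension
$n\geq15$ if $d=2$. There are a smooth action $\rho_0$ of $\A$ on $M$ and an
open set $U\subset M$ such that, for every continuous action $\rho$
sufficiently $C^0$-close to $\rho_0$,

\noindent{\bf a)} $U$ contains a non-empty compact minimal set of $\rho$;

\noindent{\bf b)} every point of $U$ has trivial stabilizer.
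\end{prop}

So the recurrent points in this minimal set are not limits of points with a
non-trivial stabilizer. As this holds on an open set of actions, the general
density theorem fails on $M$ in the $C^r$-topology for every
$0\leq r\leq\infty$.

\medskip
\noindent{\it Proof:} By Section \ref{examples} we can choose $N$ with
$n\geq2\dim N+1$. Embed $N$ in a chart of $M$. Since $N$ is parallelizable,
its normal bundle is stably trivial. The rank of this bundle exceeds $\dim N$,
so it is trivial. Thus $M$ contains an open set $N\times\{|y|<3\}$, where
$y\in\R^{n-\dim N}$. Let $\pi$ be its projection to $N$.

Let $A_1,\dots,A_d$ be the vector fields on $N$ given by a basis of $P$. Choose
smooth functions $\chi$ and $\psi$ of $|y|$, with values in $[0,1]$, such that
$\chi=1$ for $|y|\leq2$, $\chi=0$ near $|y|=3$, $\psi=1$ for $|y|\leq1$, and
$\psi=0$ for $|y|\geq2$. Put
$$Z=-\psi\sum y_i\partial_{y_i},\qquad X_j=\chi A_j+Z.$$
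These fields extend by zero to $M$. They commute, because $A_i(\chi)=0$ and
$Z(\chi)=0$. Let $\rho_0$ be the resulting action of $\R^d$, or its
restriction to $\Z^d$. Let $Q=N\times\{|y|\leq1\}$, and let $U$ be the
interior of $Q$.

For $t\in[1,3]^d\cap\A$, the map $\rho_0(t)$ sends $Q$ into
$N\times\{|y|\leq e^{-d}\}$. Hence $\rho(t)Q\subset U$ for all these $t$ if
$\rho$ is close to $\rho_0$. Put $F=\rho(2,\dots,2)$ and
$$\Omega=\bigcap_{l\geq0}F^lQ.$$
This is a non-empty compact subset of $U$. If $|t|_\infty\leq1$, then
$$\rho(t)F^{l+1}Q=F^l\rho\big(t+(2,\dots,2)\big)Q\subset F^lQ.$$
So $\Omega$ is invariant under $\A$, and it contains a minimal set. This
proves a).

For $x\in Q$ and all $t$, the point $\rho_0(t)x$ lies in
$N\times\{|y|\leq2\}$, and $\pi(\rho_0(t)x)=\pi(x)\cdot t$. If $\rho$ is close
enough to $\rho_0$, the map $\pi:\Omega\to N$ therefore satisfies the
hypothesis of Corollary \ref{both}, and $\rho$ acts freely on $\Omega$.
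Finally, suppose that $\rho(t)$ fixes a point $x\in U$. It then fixes every
$F^lx$, and so every limit point of this sequence. These limit points lie in
$\Omega$, whence $t=0$. This proves b).
\hfill\qed

\begin{rmk}
Suspending the action of Theorem \ref{four} gives a locally free action of
$\R^2$ on a closed 6-manifold fibred over the 2-torus. A $C^1$-close action is
still transverse to the fibres. Its holonomy is a $C^0$-close action of
$\Z^2$, and its compact orbits correspond to finite orbits of the holonomy. So
the $C^1$ closing lemma for $\R^2$ fails in dimension six.

Our results do not decide the closing lemma for $\Z^2$ in dimensions two and
three, or for $\R^2$ in dimensions four and five. Nor do they decide whether
fixed points with trivial linear part can persist in the $C^r$-topology for
$r<16$.
\end{rmk}

\end{document}
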